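\documentclass[reqno,11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[Thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\cn}{\mathcal{N}}
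\newcommand{\co}{\mathcal{O}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\cw}{\mathcal{W}}
\newcommand{\RG}{\mathsf{R}_G}
\newcommand{\RT}{\mathsf{R}_T}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Grk}{\operatorname{Grk}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\AV}{\operatorname{AV}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Eu}{\operatorname{Eu}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}
\parskip=4pt
\baselineskip=14pt

\title[Goldie ranks and orbit covers]{Goldie ranks of Dixmier algebras and covers of nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

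\begin{abstract}
Let $\fg$ be a complex semisimple Lie algebra. A prime Dixmier algebra $A$, such as a primitive quotient of $U(\fg)$, determines a cover of a nilpotent orbit and an equivariant Azumaya algebra on that cover. This paper proves that $A$ has the same Goldie rank as the generic fiber of the Azumaya algebra. In particular, $A$ is completely prime exactly when this fiber is a division algebra. For primitive quotients we obtain the formula conjectured by Losev and Panin, in every Lie type and for every central character. The proof is uniform. Its main step lifts the characters of equivariant modules from large positive characteristic to characteristic zero.
\end{abstract}

\maketitle

\section{Introduction} \label{s.intro}

Let $G$ be a simply connected complex semisimple group, with Lie algebra $\fg$ and enveloping algebra $U$. A Dixmier algebra is an algebra $A$ with a homomorphism $U \to A$ which makes $A$ a Harish-Chandra bimodule of finite length. The basic examples are the primitive quotients of $U$ and the quantizations of covers of nilpotent orbits. If $A$ is prime, its ring of fractions is a ring of $r \times r$ matrices over a skew field. The number $r = \Grk A$ is the Goldie rank, and $A$ is completely prime (that is, a domain) if and only if $r=1$. The aim of this paper is to express the Goldie rank of every prime Dixmier algebra in terms of an orbit cover.

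The associated variety of a prime Dixmier algebra $A$ is the closure of a nilpotent orbit $\co = G \cdot e$. Let $Q$ be the centralizer in $G$ of an $\mathfrak{sl}_2$-triple containing $e$. Hamiltonian reduction at $e$ turns $A$ into a finite dimensional semisimple algebra $A_\dagger$ with an action of $Q$. Let $V$ be a simple $A_\dagger$-module, and let $Q_V \subset Q$ be the stabilizer of its isomorphism class. Then $V$ is a projective representation of $Q_V$. Write $d_V$ for the greatest common divisor of the dimensions of the projective representations of $Q_V$ with the same Schur multiplier as $V$. Our main result (Theorem \ref{t.main}) is that
\begin{equation} \label{e.intro}
\Grk A = \frac{\dim V}{d_V}.
\end{equation}
If $H \subset G^e$ is the inverse image of $Q_V$, then $\widetilde{\co} = G/H$ is a cover of $\co$, and $\ce = G \times^H \End V$ is an Azumaya algebra on $\widetilde{\co}$. Losev and Panin \cite{LP} showed that $d_V$ is the index of $\ce$. Thus \eqref{e.intro} says that $A$ has the same Goldie rank as the generic fiber of $\ce$.

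Our starting point is Graham's paper \cite{Gra} on Springer resolutions for orbit covers, which names the theory of Dixmier algebras as one of the original reasons for studying covers. Vogan \cite{Vog86} had proposed that completely prime Dixmier algebras should correspond to covers of orbits, and the proposal had to be modified because of counterexamples (see \cite{McG90}, \cite{Vog90}). The algebras with $\dim V = 1$ do come from quantizations of covers (see \cite{Moe}, \cite{Los18}). However, Premet \cite{Pre11} found completely prime primitive quotients for which $\dim V$ is arbitrarily large. Formula \eqref{e.intro} shows that the Brauer group of the cover accounts for all such examples: $A$ is a domain if and only if the ring of sections of $\ce$ is a domain (Corollary \ref{c.domain}).

For a primitive quotient $A = U/J$, the module $V$ is a simple module for the finite $W$-algebra of $e$, and the problem of computing $\Grk A$ has a long history. Joseph \cite{Jos80} showed that Goldie ranks are values of polynomials, which he determined up to scalars. Losev \cite{Los10} proved that $\Grk A \leq \dim V$. Premet \cite{Pre11} proved that $\Grk A$ divides $\dim V$, with equality in type $A$ (see also \cite{Bru}). Losev \cite{Los15}, \cite{Los18} proved equality for integral central characters, with the exception of one orbit in type $E_8$. The closest earlier work is that of Losev and Panin \cite{LP}. They introduced $d_V$, proved that $\Grk (U/J) \leq \dim V/d_V$, and conjectured that equality holds, at least for classical $\fg$. The new content of \eqref{e.intro} is the opposite inequality. We prove it for exceptional as well as classical $\fg$, and for Dixmier algebras which need not be quotients of $U$.

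The opposite inequality asserts that $A$ has zero divisors, or equivalently, modules of small multiplicity along $\co$. Such modules are easy to construct after reduction modulo a large prime $p$, because $A$ then becomes finite over its center. There is no direct way to lift them. Instead, we replace them by $G$-equivariant modules, and show that the character of each equivariant module in characteristic $p$ is the character of a virtual module in characteristic zero (Theorem \ref{t.lift}). The character determines the multiplicity, so this is enough. Several ingredients have earlier sources. Reduction modulo $p$ was first applied to Goldie ranks by Premet \cite{Pre11}. The passage to equivariant modules adapts a theorem of Merkurjev \cite{Mer}, which was applied to Azumaya algebras in \cite{LP}. The characters we use encode formulas of the kind proved for orbits and covers in \cite{McG89} and \cite{Gra}. The statement of Theorem \ref{t.lift} was suggested by Geck's theorem \cite{Gec} on the induction of Kazhdan--Lusztig cells, although cells do not appear in the proof. We do not determine which pairs $(\co, V)$ occur, so Corollary \ref{c.domain} is a criterion for complete primality and not a list.

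The paper is arranged as follows. Section \ref{s.prelim} fixes notation and recalls facts about $W$-algebras. In Section \ref{s.cover} we attach the pair $(\co,V)$ to a prime Dixmier algebra, and prove that $\Grk A$ divides $\dim V/d_V$. Section \ref{s.char} introduces the characters, and Section \ref{s.reduction} proves the lifting theorem. In Section \ref{s.small} we construct modules of small multiplicity in characteristic $p$. Section \ref{s.main} contains the main theorem and its applications.

\section{Preliminaries} \label{s.prelim}

Let $T \subset B$ be a maximal torus and a Borel subgroup of $G$. We write $\Phi$ for the roots, $W$ for the Weyl group, $\cp$ for the weight lattice, and $\cb = G/B$ for the flag variety. The equivariant line bundle on $\cb$ attached to $\gamma \in \cp$ is $\cl_\gamma$. Let $\RT = \Z[\cp]$ and $\RG = \RT^W$. The ring $\RG$ is Noetherian and $\RT$ is a finitely generated $\RG$-module. We identify $\fg$ with $\fg^*$ by the Killing form, and write $\cn$ for the nilpotent cone. Unless we say otherwise, modules are finitely generated left modules, and $E$ denotes a finite dimensional rational representation of $G$.

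\subsection{Equivariant modules} \label{ss.equiv}
In this subsection the ground field $k$ is either $\C$ or the algebraic closure of $\F_p$ for a large prime $p$. In both cases $\RG$ is the Grothendieck ring of representations of $G$.

By a Harish-Chandra algebra we mean an algebra $A$ with a rational action of $G$ and an equivariant homomorphism $U \to A$, such that $A$ is a finitely generated left $U$-module and the differential of the action is $a \mapsto [x,a]$ for $x \in \fg$. Such an algebra is Noetherian. Let $K_0(A)$ be the Grothendieck group of $A$-modules. Let $\cH(A)$ be the category of $A$-modules with a rational $G$-action for which $A \otimes M \to M$ is equivariant, and let $K_0^G(A)$ be its Grothendieck group. For $M \in \cH(A)$ we let $A$ act on $M \otimes E$ through the first factor. This makes $K_0^G(A)$ an $\RG$-module.

If $d$ denotes the differential of the $G$-action on $M \in \cH(A)$, the formula
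$$
m x = x m - d(x) m \qquad (x \in \fg)
$$
defines a right action of $U$ which commutes with $A$. Over $\C$, this identifies $\cH(U)$ with the category of Harish-Chandra bimodules.

We call $P \in \cH(A)$ projective if it is a direct summand of some $A \otimes E$ in $\cH(A)$. In this case put
$$
\theta_P(M) = \Hom_A(P, M),
$$
with the left action of $U$ coming from the right action on $P$. This is a direct summand of $E^* \otimes M$ with the diagonal action of $\fg$. Hence $\theta_P$ is an exact functor $\cH(A) \to \cH(U)$ which does not enlarge associated varieties, and it commutes with $- \otimes E$. Suppose that the right action on $P$ factors through an equivariant quotient $C$ of $U$. Then $\theta_P$ takes values in $\cH(C)$. If $P' \in \cH(C)$ is projective, then $P \otimes_C P' \in \cH(A)$ is projective, and
\begin{equation} \label{e.adjoint}
\theta_{P \otimes_C P'} = \theta_{P'} \circ \theta_P .
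\end{equation}

The associated variety $\AV(M)$ of a $U$-module $M$ is the support of $\gr M$ for a good filtration. When $\AV(M)$ is contained in the closure of a fixed nilpotent orbit $\co$, we write $\mult M$ for the length of $\gr M$ at the generic point of $\overline{\co}$. It is additive in exact sequences.

\subsection{Dixmier algebras} \label{ss.dixmier}
Now let $k = \C$, and let $\fZ$ be the center of $U$. For $\mu \in \ft^*$, let $U_\mu$ be the quotient of $U$ by the corresponding maximal ideal of $\fZ$, with the usual $\rho$-shift. We call $\mu$ dominant if $\langle \mu, \alpha^\vee \rangle$ is not a negative integer for any positive root $\alpha$.

A Harish-Chandra algebra $A$ is a Dixmier algebra exactly when some ideal of finite codimension in $\fZ$ maps to zero in $A$. Every object of $\cH(A)$ then has finite length and finite $G$-multiplicities (see \cite{BG}, \cite{Jan}). Since $G$ is reductive, the projective objects defined above are the projective objects of $\cH(A)$ in the usual sense. Each simple object $L$ has a projective cover $P_L$. The split Grothendieck group $\sP(A)$ of projective objects has basis $\{[P_L]\}$, and it is an $\RG$-module. For the pairing
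$$
\langle P, M \rangle = \dim \Hom_{\cH(A)}(P,M)
$$
between $\sP(A)$ and $K_0^G(A)$, the bases $\{[P_L]\}$ and $\{[L]\}$ are dual, and
\begin{equation} \label{e.pairing}
\langle P \otimes E, M \rangle = \dim \Hom_G(E, \theta_P M).
\end{equation}
The right action of $\fZ$ decomposes $\cH(A)$ as a direct sum over generalized central characters. We refer to these as right central characters.

\subsection{$W$-algebras} \label{ss.walg}
Let $\co = G \cdot e$ be a nilpotent orbit, and let $\chi \in \fg^*$ correspond to $e$. Choose an $\mathfrak{sl}_2$-triple $\{h,e,f\}$, with centralizer $Q$ in $G$. Let $\fg_j$ be the $j$-eigenspace of $\ad h$, and let $\cs = e + \fg^f$ be the Slodowy slice. Put $\fm = \fg_{\leq -2}$ and $\fm_\chi = \{x - \chi(x) \mid x \in \fm\}$, and let $N$ be the unipotent group with Lie algebra $\fg_{\leq -1}$. For a Harish-Chandra bimodule $M$, define
$$
\Wh(M) = M/M\fm_\chi, \qquad M_\dagger = \Wh(M)^N .
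$$
The group $Q$ acts on both spaces, and $\cw = U_\dagger$ is the finite $W$-algebra of \cite{Pre02}. The Kazhdan filtration on $U$ puts $\fg_j$ in degree $j+2$. We use the following facts.

\begin{enumerate}
\item[(W1)] The action map $N \times \cs \to \chi + \fm^\perp$ is an isomorphism. The Kazhdan filtrations on $\Wh(U)$ and $\cw$ are nonnegative, with $\gr \Wh(U) = \C[\chi + \fm^\perp]$ and $\gr \cw = \C[\cs]$. See \cite{GG}.
\item[(W2)] The functor $M \mapsto M_\dagger$ is an exact tensor functor to $Q$-equivariant $\cw$-bimodules, and the natural map $\Wh(U) \otimes_{\cw} M_\dagger \to \Wh(M)$ is an isomorphism. See \cite[Section 4]{Gin} and \cite{Los11}. (The last assertion is a form of Skryabin's theorem. The argument of \cite[Sections 5 and 6]{GG} applies, because $\gr \Wh(M)$ is an $N$-equivariant sheaf on $N \times \cs$.)
\item[(W3)] If $\AV(M) \subset \overline{\co}$, then $\dim M_\dagger = \mult M$, and each $Q$-stable subbimodule of $M_\dagger$ is $M'_\dagger$ for a subbimodule $M'$ of $M$. See \cite[Theorem 1.3.1]{Los11}; that paper also compares its functor with the one used here.
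\end{enumerate}

If $A$ is a Dixmier algebra, then $A_\dagger$ is an algebra with an action of $Q$, and it acts on the right on the left $A$-module $\Wh(A)$. If $M \in \cH(A)$, then $M_\dagger$ is a $Q$-equivariant $A_\dagger$-module.

\section{The orbit cover of a prime Dixmier algebra} \label{s.cover}

In this section we restate \eqref{e.intro} as the equality of two integers $m(A)$ and $n(A)$, and prove that the second divides the first.

\subsection{The integers $m(A)$ and $n(A)$}

\begin{Lem} \label{l.prime}
Let $A$ be a prime Dixmier algebra.
\begin{enumerate}
\item $\AV(A)$ is the closure of a nilpotent orbit $\co$.
\item The image of $\mult : K_0(A) \to \Z$ is generated by $m(A) = \mult A / \Grk A$.
\item The algebra $A_\dagger$ is semisimple, and $Q$ permutes its simple factors transitively.
\end{enumerate}
\end{Lem}

\begin{proof}
By Goldie's theorem, every nonzero ideal of $A$ contains a regular element, and so contains a copy of the left module $A$. Let $L$ be a simple subbimodule of $A$. Then $\AV(L)$ is the closure of an orbit $\co$, by \cite{Jos85}. The ideal $ALA$ is a quotient of $A \otimes_U L \otimes_U A$, so its associated variety lies in $\overline{\co}$. Hence $\AV(A) = \overline{\co}$.

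If $a \in A$ is regular, then $\mult(A/Aa) = 0$. Therefore $\mult$ vanishes on torsion modules, and factors through the Grothendieck group of the ring of fractions. This group is $\Z$, and the class of $A$ is $\Grk A$. This proves (2).

A nonzero $Q$-stable ideal of $A_\dagger$ has the form $I_\dagger$ for a subbimodule $I$ of $A$, by (W3). By (W2), $(AIA)_\dagger = A_\dagger I_\dagger A_\dagger = I_\dagger$. Since $AIA$ contains a copy of $A$, it has the same multiplicity as $A$, so $I_\dagger = A_\dagger$. Thus $A_\dagger$ has no nonzero proper $Q$-stable ideal, which gives (3).
\end{proof}

Let $V$ be a simple $A_\dagger$-module, and let $Q_V$ be the stabilizer of its isomorphism class. This subgroup has finite index in $Q$, and it acts on $\End V$, so $V$ is a projective representation of $Q_V$. Define $d_V$ as in the introduction. (Projective representations are understood to be rational.) By (W3),
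\begin{equation} \label{e.multA}
\mult A = [Q:Q_V] (\dim V)^2 .
\end{equation}
A $Q$-equivariant $A_\dagger$-module is induced from its $V$-isotypic part. That part has the form $V \otimes V'$, where $V'$ is a projective representation of $Q_V$ whose multiplier is inverse to that of $V$, and every such $V'$ occurs. Taking duals inverts multipliers. Hence the greatest common divisor of the dimensions of the $Q$-equivariant $A_\dagger$-modules is
$$
n(A) = [Q:Q_V] \, d_V \dim V .
$$
By \eqref{e.multA}, formula \eqref{e.intro} is equivalent to $m(A) = n(A)$.

\subsection{Forgetting the group action}
The next proposition is a noncommutative version of a theorem of Merkurjev \cite{Mer}. The case of Azumaya algebras is in \cite{LP}. We need it in both characteristics, so we give a proof.

\begin{Prop} \label{p.forget}
If $A$ is a Harish-Chandra algebra over $k$, then $K_0^G(A) \to K_0(A)$ is surjective.
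\end{Prop}

\begin{proof}
Let $Z$ be a projective variety and $\cm$ a coherent module over $A \otimes \co_Z$. The cohomology groups of $\cm$ are finitely generated $A$-modules; Serre's proof applies, since polynomial rings over $A$ are Noetherian. Let $\Eu(\cm) \in K_0(A)$ be their alternating sum. If $\cm$ is flat over $\co_Z$, then $\mathcal{F} \mapsto \Eu(\cm \otimes \mathcal{F})$ is additive on coherent sheaves, and it sends the structure sheaf of a point to the class of the fiber of $\cm$. In particular, for $Z = \PP^1$ all the fibers of $\cm$ have the same class.

The group $K_0(A)$ is generated by the classes $[A/I]$, where $I$ is a left ideal. We first show that $I$ may be taken to be $B$-stable. Choose subgroups $1 = B_0 \subset \dots \subset B_n = B$, each normal in the next, with quotients $\G_a$ or $\G_m$. Suppose $I$ is stable under $B_{i-1}$. Embed $\Gamma = B_i/B_{i-1}$ in $\PP^1$ in the usual way, so that $B_i$ acts on $\PP^1$ and fixes $\infty$. The translates of $I$ form an equivariant subsheaf of $A \otimes \co_\Gamma$. Let $\mathcal{I} \subset A \otimes \co_{\PP^1}$ consist of the sections whose restrictions to $\Gamma$ lie in this subsheaf. The quotient by $\mathcal{I}$ is coherent and $B_i$-equivariant. It is torsion-free over $\co_{\PP^1}$, hence flat. Its fiber at the identity of $\Gamma$ is $A/I$, and its fiber at $\infty$ is $A/I'$ for a $B_i$-stable left ideal $I'$. So $[A/I] = [A/I']$, and the claim follows by induction.

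Now let $I$ be $B$-stable, and let $\cm$ be the sheaf $G \times^B (A/I)$ on $\cb$. It is a $G$-equivariant quotient of $A \otimes \co_{\cb}$, flat over $\co_{\cb}$, with fiber $A/I$ at the base point. Because $G$ is simply connected, the Grothendieck group of $\cb$ is spanned by the $\cl_\gamma$ (see \cite{Dem}). Writing the class of the base point in terms of these, we express $[A/I]$ as an integral combination of the classes $\Eu(\cm \otimes \cl_\gamma)$. The cohomology groups of $\cm \otimes \cl_\gamma$ belong to $\cH(A)$, so the proposition follows.
\end{proof}

\begin{Cor} \label{c.half}
If $A$ is a prime Dixmier algebra, then $n(A)$ divides $m(A)$.
\end{Cor}

\begin{proof}
For $M \in \cH(A)$, the integer $\mult M = \dim M_\dagger$ is divisible by $n(A)$. Apply Proposition \ref{p.forget} and Lemma \ref{l.prime}(2).
\end{proof}

For $A = U/J$, this recovers the inequality of \cite{LP}.

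\section{Characters and multiplicities} \label{s.char}

In this section we attach an element of $\RG$ to each equivariant module with nilpotent associated variety. The definition works in both characteristics, and lets us compare them.

Let $\fr \subset \fg$ be the sum of all the root spaces. Since $\cn \cap \ft = \{0\}$, the projection $\cn \to \fr^*$ is finite. Hence a finitely generated graded $T$-equivariant $S(\fg)$-module $F$ supported on $\cn$ is finitely generated over $S(\fr)$. A finite free resolution shows that
$$
\kappa_q(F) = \prod_{\alpha \in \Phi} (1 - q e^\alpha) \cdot \sum_i q^i \ch F_i
$$
belongs to $\RT[q^{\pm 1}]$. Let $\kappa(F)$ be its value at $q=1$. It is additive in $F$, and is unchanged by shifts of the grading.

For $M \in \cH(U)$ with $\AV(M) \subset \cn$, choose a $G$-stable good filtration and put $\kappa(M) = \kappa(\gr M)$. The usual comparison of good filtrations shows that $\kappa(M)$ does not depend on the choice, and is additive in $M$. It is $W$-invariant, and $\kappa(M \otimes E) = \kappa(M) \ch E$.

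Give $\RT$ the bilinear form $(\ , \ )$ for which the $e^\gamma$ are orthonormal.

\begin{Lem} \label{l.weyl}
Let $k = \C$. For $M$ as above,
$$
\dim \Hom_G(E,M) = \frac{1}{|W|} \big( \kappa(M), \ch E \big).
$$
Hence $\kappa(M)$ and the $G$-multiplicities of $M$ determine each other, and the same holds for virtual modules.
\end{Lem}

\begin{proof}
For $0<q<1$, the Weyl integration formula gives
$$
\sum_i q^i \dim \Hom_G(E, \gr_i M) = \frac{1}{|W|} \int \kappa_q(\gr M) \, \overline{\ch E} \, \prod_{\alpha \in \Phi} \frac{1 - e^\alpha}{1 - q e^\alpha},
$$
where the integral is over the compact torus. For $|z|=1$ we have $|1-z| \leq 2|1-qz|$. So the product is bounded, and it tends to $1$ almost everywhere as $q \to 1$. The formula follows by dominated convergence. The last assertion holds because the $\ch E$ span $\RG$.
\end{proof}

For example, if $M \cong \Ind_T^G(\C_\gamma)$ as a $G$-module, then $\kappa(M) = \sum_{w \in W} e^{w \gamma}$. So $\kappa$ records the expression of $M$ in terms of representations induced from $T$, as in the multiplicity formulas of \cite{McG89} and \cite{Gra}.

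If $\kappa = \sum n_\gamma e^\gamma$, write $\kappa^{(c)} = \sum n_\gamma \gamma^c / c!$ for the term of degree $c$ in its Taylor expansion at the identity. This is an element of the symmetric algebra of $\cp \otimes \mathbb{Q}$.

\begin{Lem} \label{l.leading}
Let $\co$ be a nilpotent orbit of codimension $c$ in $\cn$.
\begin{enumerate}
\item If $M \in \cH(U)$ and $\AV(M) \subset \overline{\co}$, then $\kappa^{(c)}(M) = \mult M \cdot \kappa^{(c)}(k[\overline{\co}])$.
\item If $k = \C$, then $\kappa^{(c)}(\C[\overline{\co}]) \neq 0$.
\end{enumerate}
\end{Lem}

\begin{proof}
We use a standard fact about graded $T$-equivariant modules over a polynomial ring (see \cite[Section 6.6]{CG} and \cite[Section 8.5]{MS}). If the support of $F$ has codimension $j$ in $\fr^*$, then the Taylor expansion of $\kappa(F)$ has no terms of degree less than $j$. The term of degree $j$ is, up to sign, the equivariant class of the support cycle of $F$. Note that $\dim \fr^* = \dim \cn$.

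The module $\gr M$ has a finite filtration whose quotients are coordinate rings of irreducible $T$-stable cones in $\overline{\co}$, twisted by characters of $T$ and shifted. Exactly $\mult M$ of these cones are equal to $\overline{\co}$. The others do not contribute to $\kappa^{(c)}$, and twisting by a character does not change the leading term. This proves (1).

For (2), we use equivariant Borel--Moore homology with rational coefficients \cite{EG}. The equivariant homology of an orbit is concentrated in even degrees. Since $\cn$ has finitely many orbits, the long exact sequences show that $H^G_*(\overline{\co}) \to H^G_*(\cn)$ is injective. Thus $[\overline{\co}]$ is nonzero in $H^G_*(\cn)$. The cone $\cn$ is contractible, and it is rationally smooth \cite[Section 2.3]{BM}. Therefore $[\overline{\co}] = \phi \cap [\cn]$ for a nonzero $W$-invariant polynomial $\phi$. Restrict to $T$ and push forward along the finite surjection $\cn \to \fr^*$. The image of $[\overline{\co}]$ is a positive multiple of $\phi \cap [\fr^*]$, which is nonzero.
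\end{proof}

\section{Reduction modulo $p$} \label{s.reduction}

The main result of this section is that a Dixmier algebra acquires no new characters when it is reduced modulo a large prime (Theorem \ref{t.lift}). The category $\cH(A)$ has infinitely many simple objects, and we can only reduce finitely many modules at a time. We get around this by proving two finiteness statements over the Noetherian ring $\RG$.

\subsection{Models} \label{ss.models}
Let $R$ be a finitely generated subring of $\C$. By a \emph{reduction} of $R$ we mean a homomorphism $R \to \F_p$ for some prime $p$. Reductions always exist: map $R$ to a number field, and take a large prime which splits completely there. Given a reduction, let $\kk$ be the algebraic closure of $\F_p$. A statement holds \emph{for $R$ large} if it holds whenever $R$ contains a suitable finite subset of $\C$. Since we may invert integers, this includes the assumption that $p$ is large.

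Let $G_R$ be the Chevalley group scheme, and $U_R$ the enveloping algebra of its Lie algebra. Any $M \in \cH(U)$ has an equivariant presentation $U \otimes E_1 \to U \otimes E_0$. For $R$ large this is defined over $R$, and its cokernel $M_R$ is a model of $M$. By generic freeness, we may assume that $M_R$ and $\gr M_R$ are free over $R$. In particular $M_R \subset M$. Put $M_\kk = M_R \otimes_R \kk$. Any two models agree for $R$ large. Any finite collection of morphisms, exact sequences and direct sum decompositions is defined over $R$ for $R$ large. The multiplication of a Dixmier algebra $A$ is a morphism $A \otimes_U A \to A$, so we obtain a Harish-Chandra algebra $A_\kk$. The same remarks apply to modules over $A$, and to modules which are equivariant for a closed subgroup of $G$.

If $\AV(M) \subset \cn$, then $\gr M_\kk$ and $\gr M$ have the same graded character, so
\begin{equation} \label{e.kappa}
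\kappa(M_\kk) = \kappa(M)
\end{equation}
for $R$ large. Similarly, if $\co$ is a nilpotent orbit and $R$ is large, the reduction of $\overline{\co}$ is the closure $\overline{\co}_\kk$ of a nilpotent orbit of the same dimension. It is reduced, and $\kappa(\kk[\overline{\co}_\kk]) = \kappa(\C[\overline{\co}])$. If $\AV(A) = \overline{\co}$, then $\AV(A_\kk) = \overline{\co}_\kk$.

Let $\cd_\mu$ be the sheaf of twisted differential operators on $\cb$ with global sections $U_\mu$, normalized so that the global sections functor is exact for dominant $\mu$ \cite{BB}. If $R$ contains the coordinates of $\mu$, it has a model $\cd_{\mu,R}$ (without divided powers). Fix $\gamma \in \cp$. The groups $H^i(\cb_R, \cd_{\mu,R} \otimes \cl_\gamma)$ are finitely generated over $U_R$, because the moment map of $T^*\cb$ is proper. For $R$ large they are free over $R$, so they commute with base change:
\begin{equation} \label{e.basechange}
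H^i(\cb_\kk, \cd_{\mu,\kk} \otimes \cl_\gamma) = H^i(\cb, \cd_\mu \otimes \cl_\gamma)_\kk .
\end{equation}
Taking $\gamma = 0$ and using \cite[Proposition 3.4.1]{BMR}, we see that $U_{\mu,\kk}$ is the central reduction of $U_\kk$ at the image $\bar{\mu}$ of $\mu$. By our definition of a reduction, $\bar{\mu}$ is defined over $\F_p$.

\subsection{Generators for the Grothendieck group}

\begin{Prop} \label{p.generators}
Let $C = U/IU$, where $I$ is an ideal of finite codimension in $\fZ$. There are $M_1, \ldots, M_s \in \cH(C)$ such that, for $R$ large and every reduction of $R$, the classes $[M_{l,\kk}]$ generate $K_0^G(C_\kk)$ over $\RG$.
\end{Prop}

\begin{proof}
The ideal $I$ contains a product of maximal ideals which contain $I$, and this relation holds over $R$. So each object of $\cH(C_\kk)$ has a finite filtration whose quotients lie in categories $\cH(U_{\mu,\kk})$, for $\mu$ in a fixed finite set. We may therefore assume that $C = U_\mu$, with $\mu$ dominant.

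Suppose first that $\mu$ is regular. For $R$ large, $\bar{\mu}$ is regular too. Write $\cd = \cd_{\mu,\kk}$. By \cite[Theorem 3.2]{BMR}, $R\Gamma$ is an equivalence from the bounded derived category of coherent $\cd$-modules to that of $C_\kk$-modules, with inverse $\cd \otimes^L_{C_\kk} -$. Let $M \in \cH(C_\kk)$. The sheaves $\cm_j = \Tor_j^{C_\kk}(\cd, M)$ are $G$-equivariant coherent $\cd$-modules, and only finitely many are nonzero. The hypercohomology spectral sequence is equivariant, and gives
$$
[M] = \sum_j (-1)^j \Eu(\cm_j)
$$
in $K_0^G(C_\kk)$. Here $\Eu$ again denotes the alternating sum of the cohomology groups.

An equivariant coherent $\cd$-module $\cm$ has a $G$-stable good filtration $F_\bullet \cm$. For $n$ large, the Spencer complex with terms $\cd \otimes \bigwedge^j \mathcal{T}_\cb \otimes F_{n-j}\cm$ is an equivariant resolution of $\cm$. (Its exactness reduces to a statement about Koszul homology, which is valid in any characteristic.) Every equivariant coherent sheaf on $\cb$ has a filtration by line bundles $\cl_\gamma$. Hence the map
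$$
\RT \to K_0^G(C_\kk), \qquad e^\gamma \mapsto \Eu(\cd \otimes \cl_\gamma)
$$
is surjective. It is $\RG$-linear, since $\cl_\gamma \otimes E$ is filtered by the $\cl_{\gamma + \gamma'}$, where $\gamma'$ runs over the weights of $E$. Choose finitely many $\gamma$ such that the $e^\gamma$ generate $\RT$ over $\RG$. By \eqref{e.basechange}, the modules $H^i(\cb, \cd_\mu \otimes \cl_\gamma)$ for these $\gamma$ have the required property.

For general dominant $\mu$, choose a regular dominant $\mu' \in \mu + \cp$. Tensoring with a line bundle $\cl$ and taking global sections is an equivalence from coherent $\cd_\mu$-modules to $U_{\mu'}$-modules \cite{BB}. Since $\mu$ is dominant, $\cd_\mu$ is a projective object. So $P = \Gamma(\cl \otimes \cd_\mu)$ is an equivariant projective $U_{\mu'}$-module, and the right action identifies $U_\mu$ with $\theta_P(P)$. As $G$ is reductive, $P$ is projective in $\cH(U_{\mu'})$. These properties persist over $\kk$ for $R$ large. For $M \in \cH(U_{\mu,\kk})$ we then have
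$$
\theta_{P_\kk}(P_\kk \otimes_{U_{\mu,\kk}} M) \cong M .
$$
Thus $\theta_{P_\kk}$ induces an $\RG$-linear surjection $K_0^G(U_{\mu',\kk}) \to K_0^G(U_{\mu,\kk})$. We obtain generators for $\mu$ by applying $\theta_P$ to generators for $\mu'$.
\end{proof}

\subsection{Projective objects}
In this subsection we work over $\C$.

\begin{Lem} \label{l.projectives}
Let $A$ be a Dixmier algebra.
\begin{enumerate}
\item Only finitely many simple objects of $\cH(A)$ have a given right central character.
\item There are projective objects $P_1, \ldots, P_t \in \cH(A)$, and an ideal $I \subset \fZ$ of finite codimension which kills each $P_i$ on the right, with the following property. Put $C = U/IU$. For every simple $L \in \cH(A)$, we have $P_L \cong P_i \otimes_C P'$ for some $i$ and some projective $P' \in \cH(C)$ with the same right central character as $L$.
\item The $\RG$-module $\sP(C)$ is finitely generated.
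\end{enumerate}
\end{Lem}

\begin{proof}
Only finitely many left central characters occur in $A$-modules, and there are finitely many simple Harish-Chandra bimodules with given left and right central characters. A simple object of $\cH(A)$ is a quotient of the finite length object $A \otimes_U L_0$, where $L_0$ is any of its simple subbimodules. This proves (1).

The right central characters which occur in $\cH(A)$ are represented by dominant weights in finitely many cosets of $\cp$ in $\ft^*$. Call two such weights equivalent if they lie in the same coset and have the same stabilizer in $W$. There are finitely many equivalence classes. Choose one weight in each, and let $P_1, \ldots, P_t$ be the indecomposable projective objects with these right central characters. Choose $I$ killing them on the right.

Suppose $\mu$ is one of the chosen weights and $\mu'$ is equivalent to $\mu$. Let $\pr_\mu$ denote projection to the right central character $\mu$. For suitable $E$, the translation functor
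$$
\Theta(M) = \pr_{\mu'}\big(\pr_\mu(M) \otimes E\big)
$$
is an equivalence between the categories of right $U$-modules with generalized central characters $\mu$ and $\mu'$. Its inverse is a functor of the same form \cite[Theorem 4.1]{BG}. By functoriality, the left action of $A$ is carried along, and we get an equivalence between the corresponding summands of $\cH(A)$. So each indecomposable projective object with right central character $\mu'$ has the form $\Theta(P_i) = P_i \otimes_C \Theta(C)$. Since $\Theta(C)$ is a direct summand of $C \otimes E$, this proves (2).

For (3), note that $C$ modulo a nilpotent ideal is a finite product of algebras $U_\mu$. Passing to this quotient preserves simple objects and projective covers, so it does not change the $\RG$-module $\sP(C)$. We may thus assume $C = U_\mu$. Let $\Delta$ be a projective Verma module for $U_\mu$, in the category $\co$ of right modules. By \cite[Theorems 3.3 and 5.9]{BG}, the functor $\Delta \otimes_U -$ takes distinct indecomposable projective objects of $\cH(U_\mu)$ to distinct indecomposable projective objects of category $\co$. The classes of the latter are linearly independent. Expanding them in Verma modules embeds $\sP(U_\mu)$ as an $\RG$-submodule of a free $\RT$-module of rank one. Hence it is finitely generated.
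\end{proof}

\subsection{Lifting characters}

\begin{Thm} \label{t.lift}
Let $A$ be a Dixmier algebra. For $R$ large and every reduction of $R$, the following holds. For each $M \in \cH(A_\kk)$ there is $\xi \in K_0^G(A)$ with $\kappa(\xi) = \kappa(M)$.
\end{Thm}

\begin{proof}
The idea is to construct $\xi$ by specifying its pairing with each projective object. We first make finitely many choices in characteristic zero.

Take $P_1, \ldots, P_t$ and $C$ as in Lemma \ref{l.projectives}. For a tuple $\mathbf{P} = (P'_1, \ldots, P'_t)$ of projective objects of $\cH(C)$, put
$$
\tau(\mathbf{P}) = \bigoplus_i P_i \otimes_C P'_i .
$$
This defines an $\RG$-linear map $\tau : \sP(C)^t \to \sP(A)$, which is surjective by Lemma \ref{l.projectives}(2). Its kernel is finitely generated, by Lemma \ref{l.projectives}(3). Choose generators $[\mathbf{P}^{j,+}] - [\mathbf{P}^{j,-}]$ of the kernel, where $1 \leq j \leq r$. By the Krull--Schmidt theorem there are isomorphisms
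\begin{equation} \label{e.relations}
\tau(\mathbf{P}^{j,+}) \cong \tau(\mathbf{P}^{j,-}), \qquad \tau(\mathbf{P}^0) \cong A
\end{equation}
in $\cH(A)$, for a suitable further tuple $\mathbf{P}^0$. Let $\Sigma$ be the finite set consisting of $\mathbf{P}^0$ and the $\mathbf{P}^{j,\pm}$. Finally, take $M_1, \ldots, M_s \in \cH(C)$ as in Proposition \ref{p.generators}.

Choose $R$ so large that this proposition applies, and that all these projective objects (as summands of free ones) and the isomorphisms \eqref{e.relations} are defined over $R$. By \eqref{e.kappa} we may also assume that
\begin{equation} \label{e.tests}
\kappa(\theta_{P'_\kk} M_{l,\kk}) = \kappa(\theta_{P'} M_l)
\end{equation}
for every $l$ and every entry $P'$ of a tuple in $\Sigma$. Fix a reduction of $R$.

Let $M \in \cH(A_\kk)$. Each $\theta_{P_{i,\kk}} M$ belongs to $\cH(C_\kk)$, so its class is $\sum_l c_{il} [M_{l,\kk}]$ for some $c_{il} \in \RG$. Define
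$$
\xi_i = \sum_l c_{il} [M_l] \in K_0^G(C).
$$
The functors $\theta$ and the map $\kappa$ are $\RG$-linear on Grothendieck groups. So \eqref{e.tests} and \eqref{e.adjoint} imply that for $\mathbf{P} = (P'_i) \in \Sigma$,
\begin{equation} \label{e.key}
\sum_i \kappa(\theta_{P'_i} \xi_i) = \sum_i \kappa\big(\theta_{P'_{i,\kk}} \theta_{P_{i,\kk}} M\big) = \kappa\big(\theta_{\tau(\mathbf{P})_\kk} M\big).
\end{equation}

Define an additive map $\varphi : \sP(C)^t \to \Z$ by $\varphi(\mathbf{P}) = \sum_i \langle P'_i, \xi_i \rangle$. By \eqref{e.pairing}, Lemma \ref{l.weyl} and \eqref{e.key}, for $\mathbf{P} \in \Sigma$ and every complex representation $E$ we have
\begin{equation} \label{e.phi}
\varphi(\mathbf{P} \otimes E) = \frac{1}{|W|} \Big( \kappa\big(\theta_{\tau(\mathbf{P})_\kk} M\big), \ch E \Big).
\end{equation}
The right hand side depends only on the isomorphism class of $\tau(\mathbf{P})_\kk$. By \eqref{e.relations}, it follows that $\varphi(\mathbf{P}^{j,+} \otimes E) = \varphi(\mathbf{P}^{j,-} \otimes E)$ for all $j$ and $E$. Therefore $\varphi$ vanishes on the kernel of $\tau$, and descends to $\sP(A)$.

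We claim that $\varphi(P_L) = 0$ for all but finitely many simple $L \in \cH(A)$. Write $P_L \cong P_i \otimes_C P'$ as in Lemma \ref{l.projectives}(2). Then $\varphi(P_L) = \langle P', \xi_i \rangle$. This vanishes unless the right central character of $L$ is one of the finitely many which occur in $\xi_1, \ldots, \xi_t$. The claim now follows from Lemma \ref{l.projectives}(1).

Hence $\xi = \sum_L \varphi(P_L) [L]$ is an element of $K_0^G(A)$, and $\langle P, \xi \rangle = \varphi(P)$ for every projective $P$. Take $P = A \otimes E$, and apply \eqref{e.phi} to $\mathbf{P}^0$. Since $\theta_A$ is the forgetful functor, Lemma \ref{l.weyl} gives $(\kappa(\xi), \ch E) = (\kappa(M), \ch E)$ for all $E$. Both $\kappa(\xi)$ and $\kappa(M)$ are $W$-invariant, so they are equal.
\end{proof}

\begin{Cor} \label{c.divides}
Let $A$ be a prime Dixmier algebra. For $R$ large and every reduction of $R$, the multiplicity of every $A_\kk$-module along $\overline{\co}_\kk$ is divisible by $m(A)$.
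\end{Cor}

\begin{proof}
By Proposition \ref{p.forget}, it is enough to consider $M \in \cH(A_\kk)$. Take $\xi$ as in Theorem \ref{t.lift}. Since $\kappa(\kk[\overline{\co}_\kk]) = \kappa(\C[\overline{\co}])$, Lemma \ref{l.leading} shows that $\mult M = \mult \xi$. This lies in $m(A) \Z$ by Lemma \ref{l.prime}(2).
\end{proof}

\section{Modules of small multiplicity} \label{s.small}

Let $A$ be a prime Dixmier algebra with associated variety $\overline{\co}$, and let $Y$ be a finite dimensional $Q$-equivariant $A_\dagger$-module. In this section we use $Y$ to construct an $A_\kk$-module whose multiplicity is $\dim Y$ times a power of $p$. The first step follows the method of \cite{Pre11}, but keeps track of the action of $Q$. This action is what allows us to descend to the function field of $\co$.

\subsection{A Whittaker module}
Put $X = \Wh(A) \otimes_{A_\dagger} Y$. This is a $Q$-equivariant $A$-module. By (W2), $X = \Wh(U) \otimes_{\cw} Y$ as a $U$-module. It is generated by $Y = 1 \otimes Y$, on which $\fm$ acts by $\chi$. Give $X$ the Kazhdan filtration generated by $Y$ in degree $0$.

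Let $\fc = [f, \fg_{\geq 1}]$. This is a graded $Q$-stable subspace of $\fg_{\geq -1}$, of dimension $\dim N$, on which $\chi$ vanishes. We have $\fm \oplus \fc = [f, \fg]$. Hence $\cs$ is the set of linear forms which agree with $\chi$ on $\fm \oplus \fc$. Recall that $\cs \cap \overline{\co} = \{\chi\}$.

\begin{Lem} \label{l.free}
The filtration on $X$ is nonnegative, and $S(\fc) \otimes Y \to \gr X$ is an isomorphism.
\end{Lem}

\begin{proof}
By (W1), $\gr \Wh(U)$ is free over $\gr \cw$. So the filtration is nonnegative, and
$$
\gr X = \C[N \times \cs] \otimes_{\C[\cs]} Y = \C[N \cdot \chi] \otimes Y .
$$
The tangent space to $N \cdot \chi$ at $\chi$ is $[\fg_{\leq -1}, e]$. It pairs perfectly with $\fc$, because $\ad e \circ \ad f$ is bijective on $\fg_{\geq 1}$. Thus $S(\fc) \to \C[N \cdot \chi]$ is a map of positively graded polynomial rings which is bijective on cotangent spaces at the origin. Such a map is an isomorphism.
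\end{proof}

\subsection{The $p$-center}
For $R$ large, the triple, the group $Q$, and the equivariant module $X$ have models over $R$, and $X_R = U_R Y_R$. By generic freeness we may assume that Lemma \ref{l.free} holds over $R$, and hence over $\kk$. We may also assume that $\chi$ is the only point of $\overline{\co}_\kk$ which agrees with $\chi$ on $(\fm \oplus \fc)_\kk$.

For $x \in \fg_\kk$ put $z(x) = x^p - x^{[p]}$. These elements generate the $p$-center $Z_p$ of $U_\kk$. They are also central in $A_\kk$, because the adjoint action on $A_\kk$ is the differential of a rational action of $G_\kk$. We identify the closed points of $\operatorname{Spec} Z_p$ with $\fg_\kk^*$, by letting $\zeta$ correspond to $z(x) \mapsto \zeta(x)^p$.

\begin{Lem} \label{l.fiber}
For $R$ large, there is a $Q_\kk$-equivariant $A_\kk$-module $\overline{X}$ of dimension $p^{\dim N} \dim Y$ on which $Z_p$ acts by $\chi$.
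\end{Lem}

\begin{proof}
We first find the support of $A_\kk$ over $Z_p$. The module $A_\kk$ has a finite filtration whose quotients are modules over algebras $U_{\mu,\kk}$. Each $\bar{\mu}$ is defined over $\F_p$, so the support is contained in the nilpotent cone (see \cite[Section 3.1]{BMR}). It is closed and $G_\kk$-stable, hence a cone. It therefore equals its asymptotic cone, which is $\AV(A_\kk) = \overline{\co}_\kk$.

If $x \in \fg_{j,\kk}$, then $x^{[p]} \in \fg_{pj,\kk}$. This has Kazhdan degree $pj+2 < p(j+2)$, so the symbol of $z(x)$ is $x^p$. By Lemma \ref{l.free}, $X_\kk$ is free of rank $p^{\dim N} \dim Y$ over the polynomial ring generated by $z(\fc_\kk)$. Hence
$$
X' = X_\kk / z(\fc_\kk) X_\kk
$$
has this dimension. It is a $Q_\kk$-equivariant $A_\kk$-module, since $\fc$ is $Q$-stable.

If $x \in \fm_\kk$ is homogeneous, then $x^{[p]} = 0$ because $p$ is large. So $z(x)$ acts by $\chi(x)^p$ on $Y_\kk$, and therefore on all of $X_\kk$. Thus every point of the support of $X'$ agrees with $\chi$ on $(\fm \oplus \fc)_\kk$. The support also lies in $\overline{\co}_\kk$, so it is contained in $\{\chi\}$. Let $\overline{X}$ be the associated graded module of $X'$ for the powers of the maximal ideal of $\chi$ in $Z_p$. This ideal is $Q_\kk$-stable, so $\overline{X}$ has the required properties.
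\end{proof}

\subsection{Passing to the generic point}

\begin{Prop} \label{p.small}
For $R$ large and every reduction of $R$, there is an $A_\kk$-module of multiplicity $p^{\dim N} \dim Y$ along $\overline{\co}_\kk$.
\end{Prop}

\begin{proof}
The variety $G/Q$ parametrizes the $\mathfrak{sl}_2$-triples whose nilpositive element lies in $\co$. The Jacobson--Morozov theorem over the field $\C(\co)$ shows that $G/Q \to \co$ has a rational section. For $R$ large, this section and the $Q$-torsor $G \to G/Q$ are defined over $R$, and the section is defined on a dense open subset of $\co_\kk$. For the rest of the proof we work over $\kk$.

Form the vector bundle $G \times^Q \overline{X}$ on $G/Q$. The algebra $A_\kk$ acts on it by bundle endomorphisms:
$$
a \cdot [g,v] = [g, (g^{-1} a) v].
$$
This is well defined because $\overline{X}$ is $Q$-equivariant. The element $z(x)$ acts on the fiber over $gQ$ by the scalar $(g \chi)(x)^p$.

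Let $\K$ be the function field of $\co_\kk$, and pull the bundle back to $\operatorname{Spec} \K$ along the section. We obtain a $\K$-vector space $\mathbb{X}$ of dimension $\dim \overline{X}$ with a $\K$-linear action of $A_\kk$. On it, $z(x)$ acts as the $p$-th power of the function $x \in \K$. So $Z_p$ acts through the graded domain $D = \kk[\overline{\co}_\kk]^p$, whose fraction field is $\K^p$. Let $M$ be the $A_\kk$-submodule generated by a basis of $\mathbb{X}$ over $\K^p$. Then $M$ is a finitely generated $D$-module of rank $[\K : \K^p] \dim \overline{X}$.

A good filtration of $M$ over $U_\kk$ is also good over $Z_p$, and $\gr Z_p$ is the ring of $p$-th powers in $S(\fg_\kk)$. Consider the length of $\gr M$ over $\gr Z_p$ at the generic point of $\operatorname{Spec} D$. As a function of a $D$-module, this length is additive, vanishes on torsion modules, and takes the value $1$ on $D$. So it equals the rank of $M$. On the other hand, it equals $[\K : \K^p] \mult M$. Therefore $\mult M = \dim \overline{X}$.
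\end{proof}

\section{The main theorem and applications} \label{s.main}

\subsection{The Goldie rank formula}

\begin{Thm} \label{t.main}
Let $\fg$ be a complex semisimple Lie algebra, $A$ a prime Dixmier algebra, and $V$ a simple $A_\dagger$-module. Then
$$
\Grk A = \frac{\dim V}{d_V}.
$$
\end{Thm}

\begin{proof}
We must show that $m(A) = n(A)$. By Corollary \ref{c.half}, it is enough to show that $m(A)$ divides $\dim Y$ for every finite dimensional $Q$-equivariant $A_\dagger$-module $Y$. Choose $R$ so large that Corollary \ref{c.divides} and Proposition \ref{p.small} apply, and that $m(A)$ is invertible in $R$. Choose a reduction $R \to \F_p$. Then $m(A)$ divides $p^{\dim N} \dim Y$, and it is prime to $p$. So it divides $\dim Y$.
\end{proof}

If $J$ is a primitive ideal of $U$, then $(U/J)_\dagger = \cw/J_\dagger$. The simple modules of this algebra form the $Q$-orbit of finite dimensional simple $\cw$-modules attached to $J$ in \cite{Los11}. Thus our $V$ and $d_V$ are those of \cite{LP}, and we obtain their conjecture without restriction on the type.

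\begin{Cor} \label{c.primitive}
Let $J$ be a primitive ideal in the enveloping algebra of a complex semisimple Lie algebra, and let $V$ be a finite dimensional simple $\cw$-module attached to $J$. Then $\Grk(U/J) = \dim V/d_V$. In particular, $\Grk(U/J) = \dim V$ if and only if the Schur multiplier of $V$ is trivial.
\end{Cor}

\begin{proof}
Only the last assertion needs comment. If the multiplier is trivial, then $d_V = 1$. Conversely, determinants show that the order of the multiplier divides the dimension of each projective representation having that multiplier. So the order divides $d_V$.
\end{proof}

\subsection{Completely prime Dixmier algebras}
Let $H$ be the inverse image of $Q_V$ under the projection $G^e \to Q$. As in the introduction, let $\widetilde{\co} = G/H$ and $\ce = G \times^H \End V$. The cover $\widetilde{\co} \to \co$ has degree $[Q:Q_V]$.

\begin{Cor} \label{c.domain}
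Let $A$ be a prime Dixmier algebra. Then $\Grk A$ is the Goldie rank of the generic fiber of $\ce$, and the following are equivalent.
\begin{enumerate}
\item $A$ is completely prime.
\item $\dim V = d_V$.
\item The generic fiber of $\ce$ is a division algebra.
\item The ring $\Gamma(\widetilde{\co}, \ce)$ is a domain.
\end{enumerate}
If these conditions hold, then $V$ is irreducible as a projective representation of $Q_V$.
\end{Cor}

\begin{proof}
The generic fiber of $\ce$ is a central simple algebra of degree $\dim V$. Its index is $d_V$ by \cite[Theorem 2.1]{LP}, so its Goldie rank is $\dim V/d_V$. Theorem \ref{t.main} now gives the first assertion and the equivalence of (1), (2) and (3). The variety $\widetilde{\co}$ is quasi-affine, since it is finite over $\co$. Hence $\Gamma(\widetilde{\co}, \ce)$ is an order in the generic fiber, and (3) is equivalent to (4). Finally, any nonzero $Q_V$-stable subspace of $V$ has dimension divisible by $d_V$.
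\end{proof}

In some types the Azumaya algebra always splits, and then only the cover remains.

\begin{Cor} \label{c.typeA}
Suppose that $\fg$ is simple of type $A_n$ or $G_2$, and let $A$ be a prime Dixmier algebra. Then $\Grk A = \dim V$. In particular, $A$ is completely prime if and only if $A_\dagger$ is commutative. In that case $A_\dagger$ is the ring of functions on a fiber of $\widetilde{\co} \to \co$, and $\mult A$ is the degree of this cover.
\end{Cor}

\begin{proof}
It is enough to show that every central extension $\widetilde{Q}_V$ of $Q_V$ by $\G_m$ splits. In type $G_2$, the group $Q$ is $G_2$, $SL_2$, $S_3$ or trivial, and all subgroups of finite index in these groups have this property.

In type $A_n$, the derived group $S$ of the identity component of $Q_V$ is a product of special linear groups, and $Q_V/S$ is diagonalizable with cyclic component group. Since $S$ is simply connected, it lifts uniquely to a subgroup of $\widetilde{Q}_V$, which is then normal. Commutators in $\widetilde{Q}_V/S$ define an alternating pairing on $Q_V/S$ with values in $\G_m$. This pairing factors through the cyclic component group, so it is trivial. Hence $\widetilde{Q}_V/S$ is diagonalizable, and the identity character of $\G_m$ extends to it. This splits the extension.
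\end{proof}

For primitive quotients in type $A$, this is a theorem of Premet \cite{Pre11}. We end with a standard cocycle twist, which shows that $\ce$ can be nontrivial even for the principal orbit.

\begin{example}
Let $G = SL_2 \times SL_2$, and let $\co$ be the principal orbit, so that $Q$ is the center $(\Z/2\Z)^2$. The first Weyl algebra $\mathbb{A} = \mathbb{A}^0 \oplus \mathbb{A}^1$, graded by parity, is a Dixmier algebra for $SL_2$. The algebra $\mathbb{A} \otimes \mathbb{A}$ quantizes the affinization $\C^4$ of the universal cover of $\co$, which is the variety $\cm$ of \cite{Gra}. For this algebra $\dim V = 1$, and the cover has degree $4$.

Choose $2 \times 2$ matrices $u$ and $v$ with $u^2 = v^2 = 1$ and $uv = -vu$, and put
$$
A = \bigoplus_{a,b \in \{0,1\}} \mathbb{A}^a \otimes \mathbb{A}^b \otimes u^a v^b .
$$
As a bimodule, $A$ is isomorphic to $\mathbb{A} \otimes \mathbb{A}$. However, $A_\dagger$ is the algebra of $2 \times 2$ matrices, on which $Q$ acts through conjugation by $u$ and $v$. So $\widetilde{\co} = \co$ and $\dim V = d_V = 2$, and the generic fiber of $\ce$ is a quaternion division algebra. In agreement with Corollary \ref{c.domain}, $A$ is a domain: its associated graded ring is a skew polynomial ring in four variables.
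\end{example}

\end{document}
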